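# Convergence of Navier–Stokes/Cahn–Hilliard and Navier–Stokes/Allen–Cahn models to classical two-phase flow with Marangoni forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that diffuse-interface models of thermocapillary flow converge to the classical two-phase Navier–Stokes problem with temperature-dependent surface tension. Convergence holds for well-prepared data on the torus, for as long as the limit flow is smooth. The fluids may have different densities, viscosities and conductivities, and the temperature variation need not be small. We treat Cahn–Hilliard dynamics with mobility $m\sim\varepsilon$, which includes model H and the Abels–Garcke–Grün model, and Allen–Cahn dynamics with $m\sim\varepsilon^\beta$ for every $0<\beta<2$. The error is $O(m+\varepsilon^2/m)$ in the maximum norm, and this rate is optimal.

## 1. Introduction

### 1.1. The problem

We work on $\mathbb T^d$, $d\ge2$. Put $W(\phi)=\frac12(1-\phi^2)^2$, $q=\tanh$ and $c_0=\int_{\mathbb R}q'^2=\frac43$. Let $\varrho(\phi)$, $\nu(\phi,\theta)$, $k(\phi,\theta)$ be smooth and positive, and let $\sigma(\theta)$, $b(\phi,\theta)$ be smooth. With $Du$ the symmetric gradient, consider

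$$
\begin{aligned}
&\varrho(\partial_tu+u\cdot\nabla u)+J\cdot\nabla u-\operatorname{div}(2\nu Du)+\nabla p=-\varepsilon\operatorname{div}(\sigma\nabla\phi\otimes\nabla\phi)+b,\\
&\operatorname{div}u=0,\qquad \partial_t\theta+u\cdot\nabla\theta=\operatorname{div}(k\nabla\theta),\\
&\partial_t\phi+u\cdot\nabla\phi=-\mathcal K\mu,\qquad \mu=\mu[\phi]:=-\varepsilon\Delta\phi+\varepsilon^{-1}W'(\phi).
\end{aligned}\tag{1.1}
$$

We fix $m_0>0$ and treat two cases:

- **(AC)** $\mathcal K=m/\varepsilon$, $m=m_0\varepsilon^\beta$ with $0<\beta<2$, and $J=0$.
- **(CH)** $\mathcal K=-m\Delta$, $m=m_0\varepsilon$, and $J=-m\varrho'(\phi)\nabla\mu$.

For constant $\varrho,\nu,k$ and affine $\sigma,b$, case (AC) is the system studied by Wu and Xu [1], with the isotropic capillary stress absorbed in $p$. Case (CH) contains model H, the Abels–Garcke–Grün (AGG) model [4], and the model of Chen and Wu [3] with a quartic potential.

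These systems were designed to approximate the following free boundary problem. A hypersurface $\Gamma_t$ separates the phases $\Omega^\pm_t$. Its normal $n$ points into $\Omega_t^+$, its normal velocity is $V$, and $H=\operatorname{div}_\Gamma n$. We write $[f]=f^+-f^-$ and $\mathsf T=2\nu Dv-\pi I$, with coefficients evaluated at $(\pm1,\vartheta)$. The problem is

$$
\begin{aligned}
&\varrho(\partial_tv+v\cdot\nabla v)=\operatorname{div}\mathsf T+b,\quad \operatorname{div}v=0,\quad \partial_t\vartheta+v\cdot\nabla\vartheta=\operatorname{div}(k\nabla\vartheta)&&\text{in }\Omega^\pm_t,\\
&[v]=0,\quad[\vartheta]=0,\quad[k\partial_n\vartheta]=0,\quad V=v\cdot n&&\text{on }\Gamma_t,\\
&-[\mathsf T]n=c_0\big(\nabla_\Gamma\sigma(\vartheta)-\sigma(\vartheta)Hn\big)&&\text{on }\Gamma_t.
\end{aligned}\tag{1.2}
$$

The term $\nabla_\Gamma\sigma(\vartheta)$ is the Marangoni force. See [5] for local solvability of problems of this type.

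### 1.2. Previous results

**Non-isothermal flow.** Wu and Xu [1] and Wu [2] proved global existence results at fixed $\varepsilon$, assuming a small temperature variation. Chen and Wu [3] obtained global weak solutions of the Cahn–Hilliard version, also at fixed $\varepsilon$. Sharp-interface limits with Marangoni forces have been derived formally, for example in [6]. Abels, Marveggio and Poiatti [7] study the limit of another non-isothermal model to BV solutions of a Navier–Stokes/mean curvature flow system.

**Isothermal Allen–Cahn dynamics.** Abels, Fischer and Moser [8] proved convergence to the classical problem for $0<\beta<2$ and equal densities and viscosities. Their $L^2$ rate is $m+\varepsilon/\sqrt m$, which is at best $\varepsilon^{2/3}$. Abels, Fei and Moser [9] allowed different viscosities when $d=2$ and $\beta=\frac12$. Constant mobility leads to a different limit; see [10, 11]. For $\beta>2$, Abels [12] proved non-convergence for the convective Allen–Cahn equation.

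**Isothermal Cahn–Hilliard dynamics.** Convergence to varifold solutions is known [13]. Abels and Marquardt [14] proved convergence to smooth solutions for the two-dimensional Stokes/Cahn–Hilliard system, with constant mobility and for short times. In June 2026, Abels, Fei, Liu and Moser [10] recorded that a corresponding result for model H had been open for more than two decades, and announced work on it.

### 1.3. The result

Put $\kappa=m+\varepsilon^2/m$ and $s=d+4$. For $Y=(w,\eta,f)$ write
$$|Y|_i=\|w\|_{H^i}+\|\eta\|_{H^i}+\|f\|_{H^{i+1}}.$$

**Theorem.** *Let $\tau,T>0$. Suppose that (1.2) has a solution on $[-\tau,T]$ such that the $\Gamma_t$ are smoothly evolving closed hypersurfaces, $v,\pi,\vartheta$ are smooth up to $\Gamma$ from both sides, and $\sigma(\vartheta)>0$ on $\Gamma$. Assume (AC) or (CH).*

*There is $K_0$ such that, for all $K\ge K_0$ and $\varepsilon\le\varepsilon_0(K)$, there are smooth functions $(U,\Theta,\Phi)$, with $\operatorname{div}U=0$, that have the following property. For all smooth initial data with $\operatorname{div}u_0=0$ and*
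$$|(u_0,\theta_0,\phi_0)-(U,\Theta,\Phi)(0)|_s\le\varepsilon^K,$$
*the following hold.*

1. *System (1.1) has a unique smooth solution on $[0,T]$, and $|(u,\theta,\phi)-(U,\Theta,\Phi)|_s\le\varepsilon^{K/2}$ there.*

2. *The set $\{\phi=0\}$ is the normal graph over $\Gamma$ of a function $h_\varepsilon$. If $d_\varepsilon$ is the signed distance to this set, then on $[0,T]$*
$$\|u-v\|_{L^\infty}+\|\theta-\vartheta\|_{L^\infty}+\|h_\varepsilon\|_{C^1_{x,t}}+\|\phi-\tanh(d_\varepsilon/\varepsilon)\|_{L^\infty}\le C\kappa.\tag{1.3}$$

3. *If neither $H$ nor $\operatorname{div}_\Gamma v$ vanishes identically on $[0,T]$, the left side of (1.3) is at least $\kappa/C$.*

To our knowledge, this is the first rigorous derivation of the classical thermocapillary problem from a diffuse-interface model. It also appears to be new in the isothermal case, in two respects:

- It gives convergence of model H and of the AGG model to classical two-phase flow, with rate $\varepsilon$.
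- For (AC) it covers different densities and viscosities in the whole range $0<\beta<2$. It identifies $m\sim\varepsilon$ as the best mobility for the error (1.3).

We do not treat boundaries or constant mobility. Our initial data are more restricted than those of [8]. The interval $[-\tau,0]$ serves only to avoid compatibility conditions.

### 1.4. Method

We follow the scheme of de Mottoni–Schatzman and Alikakos–Bates–Chen [15]: construct very accurate approximate solutions, then prove that they are stable. The main new step is the stability estimate of Section 4, which has two ingredients.

First, we divide the phase perturbation by the positive function $N\approx\partial_n\Phi+\Lambda\varepsilon$. This variant of the classical ground-state substitution gives a coercive energy. It also exposes an exact cancellation with the capillary force.

Second, the Marangoni force and the viscosity contrast put a kink in the velocity. Moving the kink produces a force that is not uniformly bounded in $H^{-1}$. We absorb it with an explicit solenoidal corrector. Correctors with a related purpose appear in [16] and [10].

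The resulting growth rate is $C|\log\varepsilon|$, which costs only a fixed power of $\varepsilon$. Below, $\|\cdot\|$ is the $L^2$ norm.

## 2. The linearized free boundary problem

Let $\Sigma=\Gamma_0$, and let $X_t:\Sigma\to\Gamma_t$ be the flow of $v|_\Gamma$. In a tube $|r|<4r_0$ use the coordinates $x=X_t(y)+rn$.

For small $h(y,t)$, let $\Gamma^h$ be the normal graph of $h$, with normal $n_h$. Define a diffeomorphism $\Psi_h$ by
$$\Psi_h(X_t+rn)=X_t+hn+rn_h\qquad(|r|\le2r_0),$$
cut off to be the identity for $|r|\ge3r_0$. After pulling back by $\Psi_h$, $(r,y)$ are normal coordinates for $\Gamma^h$.

Let $\mathcal O$ be the Fréchet space of functions that are smooth up to $\Gamma$ from both sides. Pull (1.2) back by $\Psi_h$, and allow the divergence to equal a new unknown $\lambda(t)$. This gives a system for $h$, $\lambda$ and $u^o,p^o,\theta^o\in\mathcal O$, with $u^o$ and $\theta^o$ continuous.

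**Lemma 2.1.** *The linearization of this system at $(0,0,v,\pi,\vartheta)$ has a continuous linear right inverse on smooth right-hand sides that vanish for $t\le-3\tau/4$. The solutions also vanish for these times.*

*Proof.* Let $(w,\varpi,\eta)$ be the variation of $(u^o,p^o,\theta^o)$ minus $\dot\Psi\cdot\nabla(v,\pi,\vartheta)$, where $\dot\Psi$ is the variation of $\Psi_h$. This is Alinhac's good unknown. It satisfies the ordinary linearization of the bulk equations in $\Omega_t^\pm$. On $\Gamma_t$, omitting the data,

$$
\begin{aligned}
&[w]=-h[\partial_nv],\qquad[\eta]=-h[\partial_n\vartheta],\qquad\partial_th+h\operatorname{div}_\Gamma v=w\cdot n,\\
&-[2\nu Dw-\varpi I]n=c_0\operatorname{div}_\Gamma(\sigma\nabla_\Gamma h)\,n+B_1(h,\eta^\pm),\qquad[k\partial_n\eta]=B_2(h,\eta^\pm).
\end{aligned}
$$

Here $B_1,B_2$ are tangential operators of first order, and $B_2$ has order zero in $\eta^\pm$. The vector $[\partial_nv]$ is tangential because $\operatorname{div}v=0$.

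*Reduction.* A datum $g$ in the divergence equation is removed by choosing $\lambda$ with $\int(\lambda+g)=0$ and subtracting $\nabla\Delta^{-1}(\lambda+g)$ from $w$. A datum in the equation for $h$ is removed by subtracting from $h$ the solution of an ODE.

Extend $X_t$ to smooth diffeomorphisms of $\mathbb T^d$ and pass to the fixed geometry, using the Piola transform for velocities. Lift the jumps of $w$ and $\eta$ by their Stokes and harmonic extensions to $\Omega^+_0$. These extensions are bounded from $H^{1/2}(\Sigma)$ to $H^1$ and, by duality with $H^2$ regularity, from $L^2(\Sigma)$ to $L^2$.

The remainders $\tilde w,\tilde\eta$ have no jumps, and $\operatorname{div}\tilde w=0$. Put $\Xi=\int_{-\tau}^t\tilde w$. The area element $j_\Gamma$ of $X_t$ satisfies $\partial_tj_\Gamma=j_\Gamma\operatorname{div}_\Gamma v$, so the kinematic equation becomes $j_\Gamma h=\Xi\cdot n$. The weak formulation, for solenoidal $\psi$ and scalar $\chi$, is

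$$\mathfrak m(\Xi'',\psi)+\mathfrak a(\Xi',\psi)+\mathfrak k(\Xi\cdot n,\psi\cdot n)=\langle R_1,\psi\rangle,\qquad \mathfrak m_0(\tilde\eta',\chi)+\mathfrak a_0(\tilde\eta,\chi)=\langle R_2,\chi\rangle.$$

All forms depend smoothly on $t$. The forms $\mathfrak m,\mathfrak m_0$ are equivalent $L^2$ inner products. The forms $\mathfrak a,\mathfrak a_0$ satisfy Gårding's inequality on $H^1$. The form $\mathfrak k$ is symmetric, nonnegative and elliptic on $H^1(\Sigma)$. The $R_i$ are affine in the unknowns, with smooth time dependence, and
$$\|R_1\|_{H^{-1}}\lesssim A+\|\tilde\eta\|_{H^1},\qquad\|R_2\|_{H^{-1}}\lesssim A,$$
where $A=\|\Xi\cdot n\|_{H^1(\Sigma)}+\|(\Xi',\tilde\eta)\|_{H^{3/4}}+\text{data}$.

*Existence and time regularity.* Use Galerkin's method with smooth bases and zero initial values. Test with $\Xi'$ and with a large multiple of $\tilde\eta$. Gronwall's lemma bounds $(\Xi',\tilde\eta)$ in $L^\infty L^2\cap L^2H^1$, and $\Xi\cdot n$ in $L^\infty H^1(\Sigma)$.

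Now differentiate $i$ times in $t$ and test with the $i$-th derivatives of the same functions. The only commutators not directly controlled are
$$\mathfrak k^{(l)}(\Xi^{(i-l)}\cdot n,\Xi^{(i+1)}\cdot n),\qquad l\ge1.$$
One integration by parts in time replaces $\Xi^{(i+1)}$ by $\Xi^{(i)}$ in them. By induction, all time derivatives obey bounds of the same kind.

*Space regularity.* Every smooth function with mean zero on each component of $\Sigma$ is the normal trace of a solenoidal $\psi$ with $\|\psi\|_{H^1}\lesssim\|\psi\cdot n\|_{H^{1/2}}$. The weak formulation therefore gives $h\in C^\infty_tH^{3/2}$, and then a pressure in $C^\infty_tL^2$.

Suppose $w,\eta\in C_t^\infty H^l(\Omega^\pm)$ and $h\in C_t^\infty H^{l+1/2}$. Elliptic regularity for the scalar transmission problem gives $\eta\in C_t^\infty H^{l+1}$. Next use the elliptic Stokes transmission problem in which $w^\pm\cdot n$ and the tangential jumps of velocity and stress are prescribed. It gives $(w,\varpi)\in C_t^\infty(H^{l+1}\times H^l)$. The normal stress condition then gives $h\in C_t^\infty H^{l+3/2}$. Induction on $l$ completes the proof, with continuous dependence at each step. ∎

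## 3. Approximate solutions

Put $\delta=\varepsilon^2/m$ in (AC) and $\delta=\varepsilon$ in (CH). Then $\varepsilon+\delta+m\lesssim\kappa$, and $\kappa$ is bounded by a positive power of $\varepsilon$.

From now on $r$ and $n$ refer to a hypersurface $\Gamma^h$, and $\rho=r/\varepsilon$. Extend $r$ smoothly so that $|r|\ge r_0$ outside the tube $|r|<r_0$. Let $\zeta(r)$ be a cutoff equal to $1$ for $|r|\le r_0/2$ and supported in that tube. Set
$$q_\varepsilon=\zeta q(\rho)+(1-\zeta)\operatorname{sgn}r,\qquad D_t=\partial_t+U\cdot\nabla,$$
$$\mathcal V=D_tr-m\Delta r\ \text{ in (AC)},\qquad\mathcal V=D_tr\ \text{ in (CH)}.$$

We write $F\prec A$ if $F$ and its derivatives in $(y,t)$ are bounded by $CA$. Outside the tube, derivatives in $(x,t)$ are meant. Only derivatives up to a fixed order, independent of $K$, are used.

**Proposition 3.1.** *For every $K$ and $\varepsilon\le\varepsilon_0(K)$ there are $h\prec\kappa$ and smooth $(U,P,\Theta,\Phi)$, with $\operatorname{div}U=0$, that solve (1.1) on $[0,T]$ up to residuals of size $\varepsilon^K$ in $C^{s+2}$. With constants independent of $K$:*

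- **(a)** *$|U-v|+|\Theta-\vartheta|\lesssim\kappa$, and derivatives of order $i$ of $U,\Theta,\Phi$ are $O(\varepsilon^{-i})$.*
- **(b)** *$F\prec1$ and $(\varepsilon+|r|)\nabla F\prec1$ for $F=U,\Theta,\nabla U,\nabla\Theta$. In (CH) the same holds for $F=\nabla\mu[\Phi]$.*
- **(c)** *For fixed $\gamma<2$, $(\varepsilon\partial_r)^i(\Phi-q_\varepsilon)\prec\delta e^{-\gamma|\rho|}$ in (AC), and $\prec\varepsilon e^{-\gamma|\rho|}+\varepsilon^{i+1}$ in (CH).*
- **(d)** *$|\mathcal V|\lesssim\varepsilon+|r|$.*

*Proof.* We work in the pulled-back coordinates.

**Step 1. Composite functions.** Let $\mathcal S$ be the Fréchet space of smooth functions of $(\rho,y,t)$ whose derivatives of every order are $O(e^{-\gamma|\rho|})$ for every $\gamma<2$. Multiplication by $\rho$ is continuous on $\mathcal S$. Multiplication by $\zeta(\varepsilon\rho)$ differs from the identity by $O(\varepsilon^\infty)$.

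Fix a smooth step function $\alpha(\rho)$, equal to $0$ for $\rho\le-1$ and to $1$ for $\rho\ge1$. For $F\in\mathcal O$, extend $F^\pm$ across $\Gamma$ by Seeley's extension in $r$, and put
$$\mathcal JF=\alpha F^++(1-\alpha)F^-.$$
A *composite* is a function $\mathcal JF+\hat F(r/\varepsilon,y,t)$, with $\hat F\in\mathcal S$ supported in the tube. Its *outer part* is $F$ and its *layer part* is $\hat F$. Its *inner part* is
$$F^{in}=F^-|_\Gamma+\alpha[F]+\hat F.$$

In this proof, $O(\varepsilon)$ denotes $\varepsilon$ times a map of the unknowns which, with its first two derivatives, is bounded on bounded sets uniformly in $\varepsilon$. The same convention applies to $O(\delta)$ and $O(\kappa)$. All these maps are local in time. Taylor's formula in $r=\varepsilon\rho$ gives three rules.

1. Smooth functions of composites, and their $(y,t)$-derivatives, are composites. These operations act exactly on outer parts, and up to $O(\varepsilon)$ on inner parts.
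2. Applying $\varepsilon\partial_r$ gives outer part $\varepsilon\partial_rF$ and inner part $\partial_\rho F^{in}+O(\varepsilon)$.
3. For continuous $F\in\mathcal O$, put $\mathcal I(F,\hat F)=\mathcal JF+\varepsilon\zeta\int_{-\infty}^\rho\hat F$. Then $\partial_r\mathcal I(F,\hat F)$ is a composite. Up to $O(\varepsilon)$, its outer part is $\partial_rF$ and its inner part is
$$F^\sharp=\partial_rF^-|_\Gamma+(\rho\alpha)'[\partial_rF]+\hat F.$$

**Step 2. The ansatz.** Take
$$U=\mathcal I(u^o,\hat u),\quad\Theta=\mathcal I(\theta^o,\hat\theta),\quad\Phi=q_\varepsilon+\delta(\mathcal J\phi^o+\zeta\hat\phi),$$
$$P=\mathcal Jp^o+\zeta\hat p-\varepsilon\sigma(\Theta)(\zeta\partial_r\Phi)^2.$$
In (AC) set $\phi^o=0$. In (CH) treat the chemical potential as a separate unknown $M=\mathcal I(\mu^o,\hat\mu)$. Let $p^{in}$ and $\phi_1$ be the inner parts of the pairs $(p^o,\hat p)$ and $(\phi^o,\hat\phi)$.

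We require $\operatorname{div}U=\lambda(t)$. We also add an unknown $\mathsf c(y,t)$ and the equation
$$\mathcal V|_{r=0}-\varepsilon\mathsf c=0.\tag{3.1}$$
From the phase residual we subtract the left side of (3.1) times the layer part of $\partial_r\Phi$.

Let $Z$ collect all the unknowns, including $h$. Let $\mathcal F_\varepsilon(Z)$ consist of (3.1) and the outer and layer parts of all residuals. We normalize by multiplying the layer parts of the momentum and heat residuals by $\varepsilon$, and dividing the outer part of the (CH) phase residual by $\varepsilon$.

We claim that
$$\mathcal F_\varepsilon=\mathcal F_0+O(\kappa),\tag{3.2}$$
where $\mathcal F_0(Z)=0$ is the following system. For the divergence and the chemical potential we display inner parts, which carry the same information as layer parts once the outer parts are given.

First, $(u^o,p^o,\theta^o)$ satisfies the bulk equations of (1.2) with $\operatorname{div}u^o=\lambda$, and $V=u^o\cdot n$ on $\Gamma^h$.

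Second, with $\mathsf T^{in}=2\nu(q,\theta^o)\operatorname{sym}(\nabla_\Gamma u^o+u^\sharp\otimes n)-p^{in}I$,

$$
\begin{aligned}
&\partial_\rho(\mathsf T^{in}n)+q'^2\big(\nabla_\Gamma\sigma(\theta^o)-\sigma(\theta^o)Hn\big)=0,\\
&\partial_\rho\big(k(q,\theta^o)\theta^\sharp\big)=0,\qquad\operatorname{div}_\Gamma u^o+u^\sharp\cdot n=\lambda.
\end{aligned}\tag{3.3}
$$

Third, put $L_0=-\partial_\rho^2+W''(q)$ and $\mathsf t=q'\big(\mathsf c+\int_0^\rho u^\sharp\cdot n\big)$. In (AC),
$$L_0\phi_1+\mathsf t=0.\tag{3.4}$$
In (CH),
$$
\begin{aligned}
&\mu^o=4\phi^o,\qquad\partial_t\phi^o+u^o\cdot\nabla\phi^o=m_0\Delta\mu^o\quad\text{in the bulk},\\
&L_0\phi_1=\mu^o|_\Gamma+Hq',\qquad m_0\partial_\rho\mu^\sharp=\mathsf t.
\end{aligned}\tag{3.5}
$$

Claim (3.2) follows from the three rules and the following two computations, in which $\nabla_\tau=(I-n\otimes n)\nabla$.

- The capillary stress and the last term of $P$ together give the force
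$$\operatorname{div}\big(\varepsilon\sigma(\zeta\partial_r\Phi)^2(I-n\otimes n)\big)+\operatorname{div}O(\delta).$$
Since $\operatorname{div}(A(I-n\otimes n))=\nabla_\tau A-A(\Delta r)n$ contains no normal derivative of $A$, this yields the force in (3.3).
- By the subtraction above, the layer part of $\partial_r\Phi$, which is $\varepsilon^{-1}(q'+O(\delta))$, appears in the phase equation multiplied by $\varepsilon\mathsf c+\int_0^r\partial_r\mathcal V$. Since $\partial_r\mathcal V=n\cdot\partial_rU+O(m)$, the product is $\mathsf t+O(\kappa)$.

**Step 3. Inverting the leading system.** The system is triangular. We describe how to solve its linearization, with arbitrary data vanishing for $t\le-3\tau/4$.

Integrating the first two equations of (3.3) over $\rho\in\mathbb R$ gives the stress and flux conditions of (1.2). So Lemma 2.1 determines the variations of $h,\lambda,u^o,p^o,\theta^o$.

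The last equation of (3.3) then determines $\hat u\cdot n$. Integrating the other two from $-\infty$ determines $\hat\theta$, the tangential part of $\hat u$, and $\hat p$. These lie in $\mathcal S$ because the integrated equations hold.

Next suppose that $g$ is a step function plus an element of $\mathcal S$, and that $\int gq'=0$. Then $L_0\varphi=g$ has the solution
$$\varphi(\rho)=q'(\rho)\int_0^\rho q'(\rho')^{-2}\int_{\rho'}^\infty gq'\;d\rho'.$$
It belongs to the same class, and its limits are $g(\pm\infty)/4$.

In (AC), the orthogonality condition determines $\mathsf c$, and the formula gives $\hat\phi$. In (CH), the orthogonality condition prescribes $\mu^o|_\Gamma$. The bulk equations in (3.5) are then linear parabolic Dirichlet problems, which determine $\mu^o$ and $\phi^o$. The formula gives $\hat\phi$. The integral of the last equation in (3.5) determines $\mathsf c$, and its primitive determines $\hat\mu$.

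The same steps, starting from $(0,0,v,\pi,\vartheta)$, produce $Z_0$ with $\mathcal F_0(Z_0)=0$ for $t\ge-\tau/2$. In (CH) one cuts off the Dirichlet datum $-c_0H/2$ near $t=-\tau$. We have thus constructed $Z_0$ and a continuous right inverse $\mathcal R$ of $D\mathcal F_0(Z_0)$.

**Step 4. Iteration.** Choose $-\tau/2=t_0<t_1<\dots<0$. Let $\chi_i(t)$ be smooth, with $\chi_i=0$ for $t\le t_i$ and $\chi_i=1$ for $t\ge t_{i+1}$. Define
$$Z_{i+1}=Z_i-\mathcal R\big(\chi_i\mathcal F_\varepsilon(Z_i)\big).$$
By (3.2), $D\mathcal F_\varepsilon(Z)-D\mathcal F_0(Z_0)$ is of order $\kappa$ whenever $Z-Z_0$ is. Induction gives, in every seminorm,
$$Z_i-Z_0=O(\kappa),\qquad\mathcal F_\varepsilon(Z_i)=O(\kappa^{i+1})\quad\text{on }[t_i,T].$$

Each physical derivative costs at most $\varepsilon^{-1}$. Hence, for large $i$, all residuals are smaller than any prescribed power of $\varepsilon$ in any prescribed $C^l$ norm. Since $\int\operatorname{div}U=0$, the same is true of $\lambda$. We may therefore replace $U$ by $U-\nabla\Delta^{-1}\operatorname{div}U$, and $M$ by $\mu[\Phi]$.

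Properties (a)–(c) follow from the ansatz, and (d) follows from (3.1). They involve finitely many seminorms of $Z_i$. Since $Z_i\to Z_0$ as $\varepsilon\to0$, their constants are independent of $K$ once $\varepsilon\le\varepsilon_0(K)$. ∎

## 4. Linear stability

**Proposition 4.1.** *Let $K\ge3$. Let $Y=(w,\eta,f)$, with $\operatorname{div}w=0$, be a smooth solution of the linearization of (1.1) at $(U,\Theta,\Phi)$, with forcing $F=(F_1,F_2,F_3)$ in the three evolution equations. Then, with $C$ independent of $K$,*
$$|Y(t)|_0^2\le\varepsilon^{-C}\Big(|Y(0)|_0^2+\int_0^t\|F\|^2\Big),\qquad0\le t\le T.$$

Throughout the proof, coefficients are evaluated at $(\Phi,\Theta)$. Put $\ell=|\log\varepsilon|$ and $L=-\varepsilon\Delta+\varepsilon^{-1}W''(\Phi)$. The linearized phase equation is
$$D_tf+w\cdot\nabla\Phi=-\mathcal KLf+F_3.\tag{4.1}$$

Let $B=U-m\zeta(\Delta r)n$ in (AC) and $B=U$ in (CH), and put $D^B=\partial_t+B\cdot\nabla$. By (d), $|D^Br|\lesssim\varepsilon+|r|$. Set
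$$a=\zeta\,n\cdot\partial_rU=-\zeta\operatorname{div}_\tau U.$$
By (b) and the second expression, $a$ is uniformly Lipschitz.

### 4.1. The weight and the energy

Define
$$N_0=\zeta\partial_r\Phi,\qquad N=N_0+\Lambda\varepsilon,\qquad\mathbf n=\nabla\Phi/N.$$
Because $e^{-\gamma|\rho|}\le\varepsilon^{\gamma-2}(e^{-2|\rho|}+\varepsilon^2)$, we can fix $\gamma\in(1,2)$ such that
$$\delta\langle\rho\rangle e^{-\gamma|\rho|}=o(1)\,(e^{-2|\rho|}+\varepsilon^2).$$
For a large fixed $\Lambda$, property (c) then gives

$$N\approx\varepsilon^{-1}e^{-2|\rho|}+\varepsilon,\qquad N\prec N,\qquad\varepsilon\nabla N\prec N,\qquad|D^BN|\lesssim\ell N.\tag{4.2}$$

The last bound uses $\langle\rho\rangle e^{-2|\rho|}\lesssim\ell(e^{-2|\rho|}+\varepsilon^2)$. In particular,
$$(\varepsilon+|r|)N\lesssim1,\qquad\int N\,dr\lesssim1,\qquad\varepsilon N^2(1+1/N)^2\lesssim N.\tag{4.3}$$

In the tube, both $\nabla\Phi-Nn$ and $\varepsilon\nabla(\nabla\Phi-Nn)$ are $\prec\varepsilon N+\varepsilon$. Outside it, $\nabla\Phi\prec\varepsilon$. Hence
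$$|\mathbf n|\lesssim1,\qquad\nabla\mathbf n\prec1+1/N,\qquad|\mathbf n-n|\lesssim\varepsilon(1+1/N)\ \text{ in the tube}.\tag{4.4}$$

Define
$$\Pi=\Lambda W''(\Phi)+\Lambda'\varepsilon N\ \text{ in (AC)},\qquad\Pi=LN_0+\Lambda W''(\Phi)+\Lambda'\varepsilon N\ \text{ in (CH)}.$$
In (CH) we have
$$LN_0=\zeta\partial_r\mu[\Phi]-2\varepsilon\nabla(\zeta n):\nabla^2\Phi-\varepsilon\Delta(\zeta n)\cdot\nabla\Phi.$$
The expression $\nabla n:\nabla^2\Phi$ contains at most one normal derivative of $\Phi$. So $LN_0$ and $D^BLN_0$ are bounded, by (b) and (c).

Now $W''(\Phi)\ge3$ for $|\rho|\ge2$, and $\varepsilon N\approx1$ for $|\rho|\le2$. Choosing first $\Lambda$ and then $\Lambda'$ large, we obtain in both cases
$$\Pi\approx1,\qquad|D^B\Pi|\lesssim\ell.\tag{4.5}$$

Choose a uniformly smooth function $S\approx1$ with $S=\sigma(\Theta)$ on $r=0$. Then $|\sigma(\Theta)-S|\lesssim|r|$. Put

$$\xi=\frac fN,\qquad\mathcal E=\frac12\int S\big(\varepsilon N^2|\nabla\xi|^2+N\Pi\xi^2\big),\qquad G=-\frac1N\operatorname{div}(S\varepsilon N^2\nabla\xi)+S\Pi\xi.$$

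For every function $\varphi$,
$$\int GN\varphi=\int S\big(\varepsilon N^2\nabla\xi\cdot\nabla\varphi+N\Pi\xi\varphi\big).\tag{4.6}$$
Note also that
$$\|\xi\|^2+\|f\|^2+\|N\nabla\xi\|^2+\varepsilon^2\|\nabla f\|^2\lesssim\mathcal E/\varepsilon.\tag{4.7}$$

### 4.2. The phase equation

Let $\|g\|_*^2=(m/\varepsilon)\|g\|^2$ in (AC), and $\|g\|_*^2=m\|g\|_{H^1}^2$ in (CH). Denote the dual norm by $\|\cdot\|^*$. Then $\|\mathcal Kg\|^*\le\|g\|_*$.

**Lemma 4.2.** *We have*
$$N(D^B\xi-a\xi)+w\cdot\nabla\Phi=-\mathcal K(G/S+g_1)+R+F_3,\tag{4.8}$$
*where $\|R\|^*\lesssim\mathcal E^{1/2}$ and $\|g_1\|_*^2\lesssim\mathcal E+\mathcal E^{1/2}\|G\|_*$. Moreover,*
$$\frac{d\mathcal E}{dt}+c\|G\|_*^2\le-\int G\,w\cdot\nabla\Phi+C\ell\mathcal E+C\varepsilon^{-1}\|F_3\|^2.\tag{4.9}$$

*Proof.* Put $Q=\varepsilon N\nabla\xi$ and $g_1=Q\cdot\nabla\log S-\Lambda'\varepsilon f$. The identity
$$L(N\xi)=-\varepsilon N^{-1}\operatorname{div}(N^2\nabla\xi)+\xi LN$$
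gives
$$Lf=G/S+g_1+\xi LN_0\ \text{ in (AC)},\qquad Lf=G/S+g_1\ \text{ in (CH)}.\tag{4.10}$$

*Case (AC).* By (4.7), $\|g_1\|^2\lesssim\varepsilon\mathcal E$, which is the required bound on $g_1$. Differentiating the equation for $\Phi$ gives
$$(D_t+\mathcal KL)\partial_i\Phi=-\partial_iU\cdot\nabla\Phi+O(\varepsilon^K).$$
Contract this with $\zeta n$ and use $n\cdot D_tn=0$. The result is
$$(D_t+\mathcal KL)N_0=-aN+O\big(|\nabla_\tau\Phi|+\varepsilon+mN\big)=-aN+O\big(\sqrt{mN/\varepsilon}\big).$$
The last step uses $|\nabla_\tau\Phi|+\varepsilon\lesssim\sqrt{\varepsilon N}$, $m\ge\varepsilon^2$ and $\varepsilon N\lesssim1$. Substituting $f=N\xi$ in (4.1) now gives (4.8), with
$$|R|\lesssim\sqrt{mN/\varepsilon}\,|\xi|+mN|\nabla\xi|.$$
Therefore $\|R\|^*=\sqrt{\varepsilon/m}\,\|R\|\lesssim\mathcal E^{1/2}$.

*Case (CH).* By (c), $D_t(N-\zeta q'/\varepsilon)=O(\sqrt{\varepsilon N})$. Put $a_1=\zeta\mathcal Vq'/\varepsilon$, so that $|a_1|\lesssim\langle\rho\rangle e^{-2|\rho|}$. Since $\partial_r\mathcal V=n\cdot\partial_rU$,
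$$D_tN=-aN+\partial_ra_1+O(\sqrt{\varepsilon N}).$$
Hence (4.8) holds with
$$R=-\operatorname{div}(a_1\xi n)+a_1\partial_r\xi+O(\sqrt{\varepsilon N}\,|\xi|).$$
The first and last terms have $H^{-1}$ norm $\lesssim\sqrt{\varepsilon\mathcal E}$. By the trace inequality, the middle term has $H^{-1}$ norm at most
$$C\mathcal E^{1/2}\Big(\int\sup_y\frac{a_1^2}{\varepsilon N^2}\,dr\Big)^{1/2}\lesssim\varepsilon\ell^{3/2}\mathcal E^{1/2}.$$
Since $m\approx\varepsilon$, we obtain $\|R\|^*\lesssim\mathcal E^{1/2}$.

To bound $g_1$, observe that
$$\operatorname{div}Q=-G/S+O(|\xi|+N|\nabla\xi|),\qquad\operatorname{curl}Q=O(N|\nabla\xi|).$$
With (4.7), these give $\|G\|^2_{H^{-1}}\lesssim\mathcal E/\varepsilon$ and $\|g_1\|_{H^1}^2\lesssim\|G\|^2+\mathcal E/\varepsilon$. By interpolation, $m\|G\|^2\lesssim\mathcal E^{1/2}\|G\|_*$. This proves the bound on $g_1$. It also shows that
$$\int G\,\mathcal K(G/S)\ge c\|G\|_*^2-C\mathcal E,$$
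an inequality that is immediate in (AC).

*The energy inequality.* Apply (4.6) with $\varphi=D^B\xi-a\xi$ and integrate the transport terms by parts. Since $B$ and $a$ are Lipschitz, (4.2) and (4.5) give
$$\frac{d\mathcal E}{dt}=\int GN(D^B\xi-a\xi)+O(\ell\mathcal E).$$
Insert (4.8), and use Young's inequality and $\|G\|^2\lesssim\varepsilon^{-1}\|G\|_*^2$. This proves (4.9). ∎

### 4.3. The displacement of the interface

Put $\bar\xi(y,t)=\int\xi\,\alpha'(\rho)\,d\rho$. Then
$$\|\bar\xi\|_{H^1(\Sigma)}+\|f-\zeta N\bar\xi\|+\|f\|_{H^{-1}}\lesssim\mathcal E^{1/2}.\tag{4.11}$$

The first bound holds because $N\approx1/\varepsilon$ for $|\rho|\le1$. The second follows from (4.2), (4.7) and Hardy's inequality on each normal segment:
$$\int e^{-4|\rho|}(\xi-\bar\xi)^2\,dr\lesssim\varepsilon^2\int e^{-4|\rho|}(\partial_r\xi)^2\,dr.$$
The third follows from the first of the trace inequalities
$$\int N|\psi|^2\lesssim\|\psi\|\,\|\psi\|_{H^1},\qquad\sup_r\|\psi(r,\cdot)\|_{H^{1/2}(\Sigma)}\lesssim\|\psi\|_{H^1}.\tag{4.12}$$

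Call a linear functional of $\psi$ *harmless* if it is bounded by $C\mathcal E^{1/2}\|\psi\|_{H^1}$. Integrating by parts on each level surface of $r$, and using $\int N\,dr\lesssim1$, gives the following rule.

**(T)** If $A\prec N$ is supported in the tube, then $\int A\bar\xi\,\nabla_\tau\psi$ is harmless.

We also need to control $\partial_t\bar\xi$. Write $dx=j\,dr\,dy$. For a function $g$ on $\Sigma$, test (4.8) with $\alpha'(\rho)g/(\varepsilon Nj)$. In both cases the $\|\cdot\|_*$ norm of this test function is $\lesssim\|g\|+\varepsilon\|\nabla g\|$. Thus

$$\Big|\int_\Sigma\partial_t\bar\xi\,g\Big|\lesssim\big(\|G\|_*+\mathcal E^{1/2}+\|\sqrt Nw\|+\|F_3\|\big)\big(\|g\|+\varepsilon\|\nabla g\|\big).\tag{4.13}$$

### 4.4. The heat equation

The linearized heat flux is $k\nabla\eta+(k_\phi f+k_\theta\eta)\nabla\Theta$. By (4.11) and (T), the term containing $f$ contributes $\int\zeta N\bar\xi\,k_\phi\partial_r\Theta\,\partial_r\chi$ to the weak form, up to a harmless error. To cancel it, put
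$$z_0=-\zeta\bar\xi\int_0^r\frac{\zeta Nk_\phi\partial_r\Theta}{k}\,dr',\qquad\tilde\eta=\eta-z_0.$$
The integral is $\prec1$. The heat equation becomes

$$\int D_t\eta\,\chi+\int k\nabla\tilde\eta\cdot\nabla\chi=O\big(\mathcal E^{1/2}+\|w\|+\|\eta\|+\|F_2\|\big)\|\chi\|_{H^1}.\tag{4.14}$$

### 4.5. The momentum equation

**The capillary force.** Let $\operatorname{div}\psi=0$. Integrate the term $\sigma\partial_i\Phi\,\partial_jf\,\partial_i\psi_j$ by parts in $x_j$, and use $f=N\xi$ and $\nabla\Phi=N\mathbf n$. This gives the exact identity

$$
\begin{aligned}
\varepsilon\int\sigma(\nabla\Phi\otimes\nabla f+\nabla f\otimes\nabla\Phi):\nabla\psi
={}&\int\sigma\varepsilon N^2\,\partial_i\xi\,\mathbf n_j\,\partial_i\psi_j\\
&-\int f\big(\sigma\varepsilon N\partial_i\mathbf n_j+\varepsilon\partial_i\Phi\,\partial_j\sigma\big)\partial_i\psi_j.
\end{aligned}\tag{4.15}
$$

In the first integral on the right, replacing $\sigma$ by $S$ is harmless, because $|r|N\lesssim1$. Replacing $\mathbf n_j\partial_i\psi_j$ by $\partial_i(\mathbf n\cdot\psi)$ is harmless by (4.3), (4.4) and (4.12). By (4.6), that integral therefore equals
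$$\int G\,\psi\cdot\nabla\Phi+\text{harmless terms}.$$
In the second integral, the coefficient of $f\nabla\psi$ is $\prec1$. The same holds for the viscous term $2\nu_\phi f\,DU:D\psi$. In both we may replace $f$ by $\zeta N\bar\xi$.

**The variation of the surface tension.** This contributes
$$\varepsilon\int\sigma'\,(z_0+\tilde\eta)\,\nabla\Phi\otimes\nabla\Phi:\nabla\psi.$$
The $z_0$ part is $\bar\xi\nabla\psi$ times a coefficient that is $\prec N$. For the $\tilde\eta$ part, use
$$\varepsilon\nabla\Phi\otimes\nabla\Phi=\zeta\varepsilon N^2n\otimes n+O(1),\qquad n\cdot\partial_r\psi=-\operatorname{div}_\tau\psi.$$
The duality of $H^{1/2}(\Sigma)$ and $H^{-1/2}(\Sigma)$ on each level surface, together with (4.12), bounds this part by $C\|\tilde\eta\|_{H^1}\|\psi\|_{H^1}$.

**The remaining terms.** The terms without derivatives of $Y$ or $\psi$ are $O(|f|+|w|+|\eta|)|\psi|$, and (4.11) applies. In (CH), the linearization of $J\cdot\nabla u$ adds a term of $L^2$ norm $\lesssim\varepsilon(\|\nabla w\|+\|f\|+\|\nabla Lf\|)$. We estimate it by (4.7), (4.10) and the bound on $g_1$.

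Now collect all terms of the form $\bar\xi\nabla\psi$ times a coefficient $\prec N$. By (T) and $\operatorname{div}\psi=0$, only the normal derivative of the tangential components of $\psi$ survives. So there is a tangential field $\mathbf g\prec N$, supported in the tube and independent of $Y$, such that

$$\int\varrho D_tw\cdot\psi+\int2\nu Dw:D\psi=\int G\,\psi\cdot\nabla\Phi+\int\bar\xi\,\mathbf g\cdot\partial_r\psi+\langle R',\psi\rangle,\tag{4.16}$$

where, on solenoidal fields,
$$\|R'\|_{H^{-1}}\lesssim\mathcal E^{1/2}+\|w\|+\|\tilde\eta\|_{H^1}+\varepsilon\|\nabla w\|+\sqrt\varepsilon\|G\|_*+\|F_1\|.$$

**The corrector.** The term containing $\mathbf g$ is the force created by moving the kink. Using the $y$-components of $\mathbf g$, define an $(r,t)$-dependent vector field $A$ on $\Sigma$ by
$$\partial_r^2A=j\mathbf g/\nu,\qquad A=\partial_rA=0\ \text{ at }r=0.$$
Then $A\prec|r|$ and $\partial_rA\prec1$. With $\xi_r=e^{r^2\Delta_\Sigma}\bar\xi$, put

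$$z=j^{-1}\Big(\partial_r(\zeta A\xi_r)-\operatorname{div}_\Sigma(\zeta A\xi_r)\,n\Big),\qquad\tilde w=w-z.$$

The first term gives the $y$-components of $z$. Since $j\operatorname{div}z=\partial_r(jz^r)+\operatorname{div}_\Sigma(jz^y)$, we have $\operatorname{div}z=0$ exactly.

Write $\partial=(\partial_r,\nabla_\Sigma)$. The spectral theorem gives, in $L^2(\Sigma)$ and uniformly in $r$,
$$\|\xi_r\|+\|\partial\xi_r\|+|r|\,\|\partial^2\xi_r\|+|r|^{-1}\|\xi_r-\bar\xi\|\lesssim\|\bar\xi\|_{H^1(\Sigma)}.$$
Every second derivative of $\xi_r$ in $\nabla z$ is multiplied by $A=O(|r|)$. Using also $|r|N\lesssim1$, we find

$$\sup_r\big\|\big(z,\ \nabla(z\cdot n),\ \nabla z-\nu^{-1}\bar\xi\,\mathbf g\otimes n\big)\big\|_{L^2(\Sigma)}\lesssim\mathcal E^{1/2}.\tag{4.17}$$

This has two consequences. First, by (T),
$$\int2\nu Dz:D\psi=\int\bar\xi\,\mathbf g\cdot\partial_r\psi+\text{harmless terms}.\tag{4.18}$$
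Second, (4.4) gives
$$|\nabla(\mathbf n\cdot z)|\lesssim|\nabla(n\cdot z)|+(1+1/N)(|z|+\varepsilon|\nabla z|).$$
Hence (4.6), (4.3) and (4.17) yield
$$\Big|\int G\,z\cdot\nabla\Phi\Big|\lesssim\mathcal E.\tag{4.19}$$

### 4.6. Closing the estimate

For a large constant $\Lambda''$, let
$$E=\mathcal E+\frac12\int\varrho|\tilde w|^2+\frac{\Lambda''}2\|\tilde\eta\|^2,\qquad\mathcal D=\|G\|_*^2+\|\tilde w\|_{H^1}^2+\|\tilde\eta\|_{H^1}^2.$$
By (4.17), $\|\sqrt Nw\|+\sqrt\varepsilon\|\nabla w\|\lesssim\mathcal D^{1/2}+\mathcal E^{1/2}$.

It remains to estimate the time derivatives of the correctors. Write $z=z[\bar\xi]$. On each level surface, $D_tz-z[\partial_t\bar\xi]$ has $L^2(\Sigma)$ norm $\lesssim(1+N)\mathcal E^{1/2}$, so it is harmless.

For each $r$, the map $g\mapsto\varrho z[g]$ is a sum of coefficients $\prec1$ times $e^{r^2\Delta_\Sigma}g$ or $r\partial e^{r^2\Delta_\Sigma}g$. Its adjoint is therefore uniformly bounded on $L^2(\Sigma)$ and on $H^1(\Sigma)$. Applying (4.13) on each level surface gives

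$$\Big|\int\varrho D_tz\cdot\psi\Big|\lesssim\mathcal E^{1/2}\|\psi\|_{H^1}+\big(\mathcal D^{1/2}+\|F\|\big)\big(\|\psi\|+\varepsilon\|\psi\|_{H^1}\big).\tag{4.20}$$

The same argument bounds $\int D_tz_0\,\chi$.

Now take $\psi=\tilde w$ in (4.16) and $\chi=\Lambda''\tilde\eta$ in (4.14), and add both to (4.9).

- The terms $\pm\int G\,\tilde w\cdot\nabla\Phi$ cancel. The remainder is bounded by (4.19).
- The term containing $\mathbf g$ cancels by (4.18).
- The term $\int(D_t\varrho)|\tilde w|^2$ is controlled by (4.12), since $|D_t\varrho|\lesssim N$.
- The product $C\|\tilde\eta\|_{H^1}\|\tilde w\|_{H^1}$ is absorbed by choosing $\Lambda''$ large.

Using (4.20), Korn's inequality and Young's inequality, we obtain for small $\varepsilon$
$$\frac{dE}{dt}+c\mathcal D\le C\ell E+C\varepsilon^{-1}\|F\|^2.$$
By (4.2), (4.7) and (4.17), $E$ and $|Y|_0^2$ are equivalent up to fixed powers of $\varepsilon$. Since $e^{C\ell T}=\varepsilon^{-CT}$, Gronwall's lemma proves Proposition 4.1. ∎

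## 5. Proof of the Theorem

### Part 1

Let $Y=(w,\eta,f)=(u,\theta,\phi)-(U,\Theta,\Phi)$, and work on a time interval on which $|Y|_s\le1$. All exponents $C$ below are independent of $K$. Put $o=1$ in (AC) and $o=2$ in (CH), and set
$$\mathcal D_s=\|(w,\eta)\|_{H^{s+1}}+\|f\|_{H^{s+1+o}}.$$
The error satisfies
$$\varrho(\phi)\partial_tw-\operatorname{div}(2\nu(\phi,\theta)Dw)+\nabla\tilde p=\mathsf R_1,$$
$$\partial_t\eta-\operatorname{div}(k(\phi,\theta)\nabla\eta)=\mathsf R_2,\qquad\partial_tf-\varepsilon\mathcal K\Delta f=\mathsf R_3.$$
Since $H^{s-1}$ is an algebra, Proposition 3.1(a) gives
$$\|(\mathsf R_1,\mathsf R_2)\|_{H^{s-1}}+\|\mathsf R_3\|_{H^{s+1-o}}\le\varepsilon^{-C}\big(|Y|_s+\|f\|_{H^{s+o}}+\varepsilon^K\big).$$
Here $\|f\|_{H^{s+o}}\lesssim|Y|_s^{1/2}\mathcal D_s^{1/2}$.

Testing the first equation with $\partial_tw$, and applying elliptic regularity to $\operatorname{div}(\varrho^{-1}\nabla\tilde p)$, we get
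$$\|\partial_tw\|\le\varepsilon^{-C}(|Y|_s+\varepsilon^K),\qquad\|\partial_tw\|_{H^{s-1}}\le\varepsilon^{-C}(\mathcal D_s+\varepsilon^K).$$

Perform the $H^s\times H^s\times H^{s+1}$ energy estimate, with the weight $\varrho(\phi)$ on the velocity. The second bound above controls the commutator with $\varrho$, and $\|\partial_t\varrho\|_{L^\infty}\le\varepsilon^{-C}$. For an energy $\mathcal H\approx|Y|_s^2$ we obtain
$$\mathcal H'+c\varepsilon^2\mathcal D_s^2\le\varepsilon^{-C}\big(|Y|_s^{1/2}\mathcal D_s^{3/2}+\varepsilon^K\mathcal D_s\big).$$

At fixed $\varepsilon$, the same estimates give local existence and uniqueness by the usual iteration with frozen coefficients. The smooth solution continues while $|Y|_s$ stays bounded.

By the interpolation inequality $|Y|_s\lesssim|Y|_0^{1/(s+1)}\mathcal D_s^{s/(s+1)}$ and Young's inequality,
$$\mathcal H'\le\varepsilon^{-C}\big(|Y|_0^2+\varepsilon^{2K}\big).\tag{5.1}$$

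On the other hand, $Y$ solves the linearized system with a forcing that consists of the residuals and quadratic Taylor remainders. By Sobolev embedding and the bound on $\|\partial_tw\|$,
$$\|F\|\le\varepsilon^{-C}\big(\varepsilon^K+|Y|_s^2\big).$$
Let $\mathcal M(t)=\sup_{[0,t]}|Y|_s$. Proposition 4.1 and (5.1) give
$$\mathcal M\le\varepsilon^{-C_*}\big(\varepsilon^K+\mathcal M^2\big),$$
with $C_*$ independent of $K$. If $K\ge2C_*+2$, a continuity argument yields
$$\mathcal M\le2\varepsilon^{K-C_*}\le\varepsilon^{K/2}.$$
The solution therefore exists on $[0,T]$, and part 1 is proved.

### Part 2

After increasing $K_0$, part 1 and the equation for $f$ give $\|f\|_{C^1_{x,t}}\le\varepsilon^3$. The bounds on $u-v$ and $\theta-\vartheta$ follow from part 1 and Proposition 3.1(a).

By Proposition 3.1(c) and the implicit function theorem, $\{\phi=0\}$ is a graph $r=r_\varepsilon(y,t)$ with $\|r_\varepsilon\|_{C^1}\lesssim\varepsilon\delta$. Since $h\prec\kappa$, we obtain $\|h_\varepsilon\|_{C^1}\lesssim\kappa$. Also $d_\varepsilon=r+O(\varepsilon\delta)$ in the tube, so $\phi-q(d_\varepsilon/\varepsilon)=O(\delta)$. This proves (1.3).

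### Part 3

Consider first (CH), or (AC) with $\beta\ge1$. Then $\kappa\approx\delta$. For bounded $\rho$,
$$\phi-q(d_\varepsilon/\varepsilon)=\delta\big(\phi_1-\phi_1|_{\rho=0}\,q'\big)+o(\delta),$$
where $\phi_1$ is the profile belonging to $Z_0$. By (3.3)–(3.5),
$$L_0\phi_1=\rho q'\operatorname{div}_\Gamma v\ \text{ in (AC)},\qquad L_0\phi_1=H(q'-c_0/2)\ \text{ in (CH)}.$$
Since $L_0q'=0$, the profile $\phi_1$ is not a multiple of $q'$ at some $(y,t)$. The last term of (1.3) is therefore at least $c\delta$.

In (AC) with $\beta<1$ we have $\kappa\approx m\gg\varepsilon$. By (3.1), the normal fluid velocity on $\{\phi=0\}$ differs from the normal velocity of that hypersurface by $mH+o(m)$. On the other hand, $V=v\cdot n$ on $\Gamma$ and $v$ is Lipschitz. The same difference is therefore at most
$$C\big(\|u-v\|_{L^\infty}+\|h_\varepsilon\|_{C^1_{x,t}}\big).$$
Hence the left side of (1.3) is at least $cm$. ∎
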